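\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[round]{natbib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\title{Classical limit of Hamiltonian lattice gauge theory at large $N$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real time dynamics of $U(N)$ lattice gauge theory, in any dimension, when $N\to\infty$ at fixed 't~Hooft coupling. For coherent initial states we prove, at every coupling and for all times, that Wilson loops converge to an explicit master field. This field solves the classical lattice Yang--Mills equations with operator initial data. The fluctuations become a free Bose field, whose commutator is given by the linearized equations, and every connected correlation function has 't~Hooft's expansion in $1/N^2$ to all orders. For the interacting ground state we prove convergence at all times, provided that the coupling exceeds a threshold independent of $N$. All estimates are uniform in the volume.
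\end{abstract}

\section{Introduction.}

It was observed by \citet{tH} that a $U(N)$ gauge theory should simplify when $N\to\infty$ with $g^2N$ fixed: the connected correlation of $n$ normalized Wilson loops is formally a series in the powers $N^{2-2n-2g}$, $g\geq0$. \citet{Wi} concluded that the loops should concentrate on a single master field. \citet{Ya} argued that in the Hamiltonian formulation this is a classical limit, with $\hbar=N^{-2}$, to be reached through coherent states. These arguments are formal, and the rigorous results concern the Euclidean measure. In two dimensions the master field was constructed by \citet{Le}. In higher dimensions \citet{Ch} obtained the limit at strong coupling and \citet{CJ} the $1/N$ expansion; see also \citet{Ja}, \citet{SZZ} and \citet{CPS}. For the unitary time evolution we know of no proof that the limit exists, at any finite coupling, except in models that reduce to free fermions, such as a single plaquette \citep{JS}. In this paper we give such a proof.

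Coherent states were first used to prove classical limits by \citet{He} and \citet{GV}. The method was later applied to mean field bosons \citep{RS}, to spin systems \citep{FKL} and to self-interacting fields \citep[see][and its references]{AMZ}. A related work is the treatment by \citet{Fa} of the Nelson Hamiltonian, which like ours does not conserve the number of quanta. There the rescaled Heisenberg fields are compared with the classical solution in coherent states. The evolution is controlled by comparing it with one that is cut off at a number of quanta growing as a power of $1/\lambda$, where $\lambda$ is the small parameter, and the error is shown to be $\lambda^2$ rather than $\lambda$. One step of our proof uses a similar cut off, and our error has the same order, with $\lambda=1/N$.

\subsection{The Hilbert space and the quantum fields.}

Fix $d\geq2$ and $M\geq3$, and let $\Lambda$ be the set of positively oriented links of $(\mathbb Z/M\mathbb Z)^d$. Let $\F$ be the free group generated by $\Lambda$. We identify $w\in\F$ with its reduced word, of length $|w|$, in which $e^{\pm1}$ occurs $|w|_e$ times. A \emph{loop} is a cyclically reduced word that describes a closed path.

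The Hilbert space is $\Hs=L^2(U(N)^\Lambda)$, with normalized Haar measure. The constant function $\Omega=1$ is the \emph{electric vacuum}. The link variable $U_e$ acts as a unitary operator on $\C^N\otimes\Hs$, and $U_w$ is the product of these operators along $w$. An operator $X$ on $\C^N\otimes\Hs$ is a matrix with operator entries. Its normalized trace $\tr X=N^{-1}\sum_iX_{ii}$ acts on $\Hs$, and $\norm{\tr X}\leq\norm X$. We write $x_w=\tr U_w$.

Let $(\T_c)$ be a basis of Hermitian matrices with $\Tr\T_c\T_{c'}=\delta_{cc'}$, and set
\begin{equation*}
L_{e,c}f=-i\frac{\de}{\de s}f(\dots,\ee^{is\T_c}U_e,\dots)\Big|_{s=0},\qquad
\Delta_e=\sum_cL_{e,c}^2,\qquad \Pi_e=\frac1N\sum_c\T_c\otimes L_{e,c}.
\end{equation*}
The rescaled electric field is the self-adjoint operator $E_e=\Pi_e-\frac12$ on $\C^N\otimes\Hs$. It is unbounded.

\subsection{The Kogut--Susskind Hamiltonian.}

With 't~Hooft coupling $\gamma>0$, and up to normalization, the Hamiltonian of \citet{KS} is
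\begin{equation}\label{eq:KS}
H_\gamma=\frac{\gamma}{2N}\sum_e\Delta_e-\frac{N^2}{\gamma}\sum_px_p ,
\end{equation}
where $p$ runs over the oriented plaquettes. We consider more generally
\begin{equation}\label{eq:H}
H(t)=\frac1{2N}\sum_ea_e(t)\Delta_e+N^2\sum_{|\ell|\leq R}b_\ell(t)\,x_\ell ,\qquad t\geq0 .
\end{equation}
The second sum runs over loops. The couplings are piecewise constant in $t$ and independent of $N$, with $a_e$ real, $b_{\ell^{-1}}=\overline{b_\ell}$ and $|a_e|,|b_\ell|\leq K$. \emph{No smallness of $K$ is assumed.}

Let $\mathcal U(t)$ be the propagator. The Heisenberg fields are $U_w(t)=\mathcal U(t)^*U_w\,\mathcal U(t)$ and $E_e(t)=\mathcal U(t)^*E_e\,\mathcal U(t)$, and the Wilson loops are $W_\ell(t)=\tr U_\ell(t)$.

\subsection{The classical equations.}

The cyclic derivative of a word is
\[
D_ew=\sum_{w=ueu'}eu'u-\sum_{w=ue^{-1}u'}u'ue^{-1},
\]
and $D_eU_w$ is its value on the link variables. The classical lattice Yang--Mills equations in temporal gauge are
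\begin{equation}\label{eq:cl}
\partial_tU_e=ia_eE_eU_e,\qquad \partial_tE_e=J_e(t,U):=-i\sum_\ell b_\ell(t)D_eU_\ell .
\end{equation}
We solve them for operators. A \emph{datum} is a family of unitary operators $U_e$ and self-adjoint operators $E_e$ on a separable Hilbert space; no commutation relations are imposed. With $\theta_e(t)=\int_0^ta_e$, a solution is a pair $U_e(t)$, $E_e(t)=E_e+F_e(t)$ such that
\begin{equation}\label{eq:int}
\begin{aligned}
U_e(t)&=\ee^{i\theta_e(t)E_e}U_e+i\int_0^ta_e(s)\,\ee^{i(\theta_e(t)-\theta_e(s))E_e}F_e(s)U_e(s)\,\de s,\\
F_e(t)&=\int_0^tJ_e(s,U(s))\,\de s .
\end{aligned}
\end{equation}
Every datum has a unique global solution (proposition~\ref{p:exist}).

Given a loop $\ell'$ and a time $s$, we also need the linearized problem
\begin{equation}\label{eq:lin}
\begin{gathered}
\partial_tU'_e=ia_e\bigl(E_e(t)U'_e+E'_eU_e(t)\bigr),\qquad \partial_tE'_e=J'_e,\\
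U_e'(s)=0,\qquad E'_e(s)=-iD_eU_{\ell'}(s).
\end{gathered}
\end{equation}
The prime is extended to products, and so to $J_e$ and $U_\ell$, by the Leibniz rule, with $(U_e^*)'=-U_e^*U_e'U_e^*$.

The \emph{master datum} lives on $\ell^2(\F)$:
\begin{equation}\label{eq:master}
U_e\delta_w=\delta_{ew},\qquad
E_e\delta_w=\begin{cases}+\frac12\delta_w&\text{if $w$ begins with the letter $e$,}\\-\frac12\delta_w&\text{otherwise.}\end{cases}
\end{equation}
We set $\omega=\delta_1$. The \emph{master field} is the solution of \eqref{eq:cl} with this datum.

\subsection{The classical limit.}

Fix $T>0$. An \emph{observable} $Y$ is a noncommutative polynomial in the symbols $U_e(t)^{\pm1}$ and $\exp(isE_e(t))$, with $0\leq t\leq T$ and $|s|\leq T$. Different factors may carry different times, so Wilson loops with timelike sides are included. We write $\tr Y$ for the corresponding operator on $\Hs$, and $Y^{\cl}$ for the value of $Y$ on the master field.

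We call \emph{coherent} the states produced from $\Omega$ by an evolution of the form \eqref{eq:H}. An example is $\exp(iN^2\sum_\ell b_\ell x_\ell)\Omega$. The preparation can be included in $H(t)$, so it is enough to state our results for $\Omega$.

\subsection{Notation.}

We put $\hbar=N^{-2}$ and $\langle A\rangle=\langle\Omega,A\Omega\rangle$. The connected correlations $\kappa$ are defined by
\[
\langle A_1\cdots A_n\rangle=\sum_\pi\prod_{B\in\pi}\kappa(A_j:j\in B),
\]
where $\pi$ runs over the partitions of $\{1,\dots,n\}$ and each block keeps its order. Operators on $\C^N\otimes\Hs$ act column by column on matrix valued functions $f$, for which $\norm f^2=\int\tr f^*f$. Constants never depend on $N$ or on the volume $M$.

Section~\ref{s:main} contains the statements. Section~\ref{s:cl} treats the classical equations. Section~\ref{s:q} treats the Heisenberg equations and the cut off, and proves theorem~\ref{t:1}. Section~\ref{s:lim} proves theorems~\ref{t:2} and~\ref{t:3}.

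\section{Main results and outline of their proofs.}\label{s:main}

\subsection{Size of the quantum fluctuations.}

\begin{thm}\label{t:1}
There is $C=C(d,R,K)$ such that, for all loops $\ell,\ell'$ and all $s,t\geq0$:
\begin{enumerate}[i.]
\item $\norm{[W_\ell(t),W_{\ell'}(s)]}\leq N^{-2}|\ell||\ell'|\,\ee^{C|t-s|-\dist(\ell,\ell')}$;
\item $\norm{(W_\ell(t)-\langle W_\ell(t)\rangle)\Omega}\leq N^{-1}|\ell|\,\ee^{Ct}$.
\end{enumerate}
\end{thm}

The Heisenberg fields, regarded as matrices with operator entries, solve \eqref{eq:cl} exactly. Their commutators with a Wilson loop therefore solve \eqref{eq:lin}, and point i follows from Gronwall's lemma. For point ii, the electric energy plays the role of a number operator for the fluctuations.

\subsection{Classical limit in coherent states.}

\begin{thm}\label{t:2}
Let $Y_1,\dots,Y_n$ be observables. There are numbers $c_g(Y_1,\dots,Y_n)$, independent of $N$, such that for every $m\geq0$
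\begin{equation}\label{eq:main}
\Bigl|\kappa(\tr Y_1,\dots,\tr Y_n)-\sum_{g<m}c_g(Y_1,\dots,Y_n)N^{2-2n-2g}\Bigr|\leq CN^{2-2n-2m}.
\end{equation}
For $n=1$ the leading coefficient is $c_0(Y)=\langle\omega,Y^{\cl}\omega\rangle$. The constant $C$ depends only on $d,R,K,T,m,n$ and on the degrees and coefficients of the $Y_j$.
\end{thm}

\begin{corollary*}
Let $y=\langle\omega,Y^{\cl}\omega\rangle$ and $\Phi(Y)=N(\tr Y-y)$.
\begin{enumerate}[i.]
\item $|\langle\tr Y\rangle-y|\leq CN^{-2}$ and $\norm{(\tr Y-y)\Omega}\leq CN^{-1}$.
\item $\langle\Phi(Y_1)\cdots\Phi(Y_n)\rangle$ converges to the sum, over all pairings, of $\prod_{\{i<j\}}c_0(Y_i,Y_j)$.
\item Let $s\leq t\leq T$, and let $U'$ solve \eqref{eq:lin} along the master field. Then
\[
\bigl\lVert\bigl(iN^2[W_{\ell'}(s),W_\ell(t)]-\langle\omega,U'_\ell(t)\omega\rangle\bigr)\Omega\bigr\rVert\leq CN^{-1}.
\]
\end{enumerate}
\end{corollary*}

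The proof has three steps. We first approximate the classical flow by words in $U_e^{\pm1}$ and $\ee^{isE_e}$, with an error that decays faster than any power of their length. On states with at most $N/2$ quanta the electric field has norm at most one. This lets us replace the evolution with a cut off one, and then with a polynomial. Finally, the expectation of a polynomial is a rational function of $\hbar$. We control its Taylor coefficients by operator norms, using the polynomial method of \citet{CGTV}.

\subsection{Classical limit in the ground state.}

By the Perron--Frobenius theorem, $H_\gamma$ has a unique normalized positive ground state $\Omega_\gamma$.

\begin{thm}\label{t:3}
There is $\gamma_0=\gamma_0(d)$ with the following property. For $\gamma\geq\gamma_0$ and every $M$ there exist a datum and a unit vector $\omega_\gamma$ in its Hilbert space such that, for every evolution \eqref{eq:H} and every observable $Y$,
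\[
\lim_{N\to\infty}\bigl\lVert\bigl(\tr Y-\langle\omega_\gamma,Y^{\gamma}\omega_\gamma\rangle\bigr)\Omega_\gamma\bigr\rVert=0 .
\]
Here $Y^\gamma$ is the value of $Y$ on the solution of \eqref{eq:cl} with that datum. The convergence is uniform in $M$.
\end{thm}

Taking $H(t)=H_\gamma$, all real time vacuum correlation functions of Wilson loops converge and factorize. The theorem also covers a sudden change from $\gamma$ to an arbitrary coupling. For the proof we construct a state $\exp(N^2S)$ whose local energy is constant up to terms quadratic in the fluctuations. We then show that, relative to this state, $\Omega_\gamma$ has bounded excitation energy per link.

\subsection{Discussion of the results.}

Theorem~\ref{t:2} establishes, in real time, the three predictions recalled in the introduction: the master field, the classical dynamics with Gaussian fluctuations, and the expansion in $N^{-2}$. Unlike the Euclidean results in higher dimensions, it needs no condition on the coupling. Theorem~\ref{t:3} is a Hamiltonian, real time counterpart of the strong coupling theorem of \citet{Ch}.

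Point i of theorem~\ref{t:1} is a Lieb--Robinson bound with a prefactor $N^{-2}$; for the dynamics at fixed $N$ see \citet{GR}. It shows that in any state Wilson loops almost commute up to times of order $\log N$. This is the lower bound on the scrambling time proposed by \citet{SS}, in its commutator form, for this model.

Several ingredients come from elsewhere. That master fields should be operators obeying the Heisenberg equations was proposed, formally, by \citet{Ha} and \citet{HS}. The matrix $\Pi_e$ was used in free probability by \citet{Bi}. The polynomial method was adapted to Haar unitaries by \citet{MS}, and expansions for smooth functions of Haar unitaries were obtained in another way by \citet{Pa}. The weighted norms of section~\ref{s:gs} are modelled on those of \citet{GN}.

We keep the lattice spacing fixed and treat only the group $U(N)$. We prove nothing about the ground state for $\gamma<\gamma_0$, and for $\gamma\geq\gamma_0$ we obtain only the leading order.

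\section{Classical theory.}\label{s:cl}

\subsection{Existence and uniqueness.}

Given a datum, consider finitely many unknown bounded operators $y_\alpha$ and the system
\begin{equation}\label{eq:tame}
y_\alpha(t)=\Gamma_\alpha(t,t_0)y_\alpha(t_0)+\int_{t_0}^t\Gamma_\alpha(t,s)f_\alpha(s,y(s))\,\de s .
\end{equation}
We assume the following, for some $p\geq2$ and $K'>0$.
\begin{itemize}
\item $\Gamma_\alpha(t,s)$ is the identity, or left or right multiplication by $\exp(i(\vartheta_\alpha(t)-\vartheta_\alpha(s))E_e)$ for some link $e$, where $\vartheta_\alpha$ is real and $K'$-Lipschitz.
\item $f_\alpha(s,\cdot)$ is a noncommutative polynomial of degree at most $p$, piecewise constant in $s$. The moduli of its coefficients sum to at most $K'$.
\end{itemize}
Integrals are strong integrals. Iterating \eqref{eq:tame} gives a formal series $\sum_ky^{(k)}_\alpha(t)$, where $y^{(k)}_\alpha$ collects the terms with $k$ integrations. It is an integral of words in the initial values and the exponentials, each with at most $C(k+1)$ letters. Its \emph{$\varrho$-mass} is the total variation of this integral when each initial value is given the weight $\varrho$ and each exponential the weight one.

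\begin{lemma}\label{l:series}
For $\varrho\geq1$ there is $h=h(\varrho,p,K')>0$ such that, for $0\leq t-t_0\leq h$, the $\varrho$-mass of $y_\alpha^{(k)}(t)$ is at most $2\varrho\,2^{-k}$. If all initial values have norm at most $\varrho$, the series converges to the unique bounded solution.
\end{lemma}

\begin{proof}
Let $z(t)=\sum_kz_kt^k$ solve $\dot z=K'z^p$, $z(0)=\varrho$. By induction on $k$, the $\varrho$-mass is at most $z_k(t-t_0)^k$. Choose $h$ so that $z(2h)\leq2\varrho$. The series then converges in norm and solves \eqref{eq:tame}. Uniqueness holds because polynomials are Lipschitz on bounded sets.
\end{proof}

\begin{proposition}\label{p:exist}
For every datum, \eqref{eq:int} has a unique global solution. The operators $U_e(t)$ are unitary, the $F_e(t)$ are self-adjoint, and $\norm{F_e(t)}\leq Ct$ with $C=C(d,R,K)$.
\end{proposition}

\begin{proof}
Introduce unknowns $\bar U_e$ in place of $U_e^*$, with the adjoint equation. The system for $(U,\bar U,F)$ has the form \eqref{eq:tame}, with $p$ and $K'$ depending only on $d,R,K$. Since $(D_ew)^*=-D_e(w^{-1})$ and $b_{\ell^{-1}}=\overline{b_\ell}$, the triple $(\bar U^*,U^*,F^*)$ solves the same system. By uniqueness, $\bar U=U^*$ and $F=F^*$.

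The operator $Z=\ee^{-i\theta_eE_e}U_e(t)$ then solves $\dot Z=ia_e\ee^{-i\theta_eE_e}F_e\ee^{i\theta_eE_e}Z$. The generator is bounded and skew-adjoint, so $U_e(t)$ is unitary. Hence $\norm{J_e}\leq C$ and $\norm{F_e(t)}\leq Ct$, and the local solution can be continued for all times.
\end{proof}

\subsection{Approximation by polynomials.}

An \emph{exponential polynomial of size $q$} is an integral, with respect to a complex measure of total variation at most $\ee^q$, of words with at most $q$ letters $U_e^{\pm1}$ and $\ee^{isE_e}$, $|s|\leq q$.

Let $Y$ assign a bounded operator to each datum. We call $Y$ \emph{regular} if there are constants $C,\beta$ and exponential polynomials $Q_k$ of size $(Ck)^\beta$ such that
\begin{equation}\label{eq:reg}
\norm{Y-Q_k}\leq C2^{-k}\qquad\text{for all data and all }k\geq1 .
\end{equation}
Sums, products and adjoints of regular functions are regular.

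\begin{proposition}\label{p:reg}
Every observable is regular, and so is $U'_\ell(t)$ for $s\leq t\leq T$. The constants depend only on $d,R,K,T$ and on the degree and coefficients of the observable, respectively on $|\ell|$ and $|\ell'|$.
\end{proposition}

\begin{proof}
Suppose that the solution of \eqref{eq:tame} has norm at most $B$ on an interval of length at most $T$, for all data. Suppose also that the $y_\alpha(t_0)$ are regular, uniformly in $\alpha$. We claim that the $y_\alpha(t)$ are regular too.

Apply lemma~\ref{l:series} with $\varrho=B+2$, and let $t-t_0\leq h$. Truncating the series at order $k$ produces an error $C2^{-k}$. Since $j(B+1)^{j-1}\leq(B+2)^j$, the truncated series is Lipschitz on initial values of norm at most $B+1$, with a constant independent of $k$. We may therefore replace the initial values with their approximations $Q_k$, at a further cost $C2^{-k}$. If these have size $q$, the result is an exponential polynomial of size $Ck(q+1)$. So regularity is preserved over a time $h$, and the claim follows after $\lceil T/h\rceil$ steps.

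By proposition~\ref{p:exist}, the claim applies to $(U,U^*,F)$. It applies to $y(\sigma)=\exp(i\sigma E_e(t))$, which is unitary and solves
\[
y(\sigma)=\ee^{i\sigma E_e}+i\int_0^\sigma\ee^{i(\sigma-\sigma')E_e}F_e(t)y(\sigma')\,\de\sigma' ;
\]
here we regard $F_e(t)$ as a constant unknown. Finally, it applies to $(U,U^*,F,U',E')$, starting at time $s$. Indeed the integral form of \eqref{eq:lin} is linear in $(U',E')$ with bounded coefficients, so its solution is bounded by Gronwall's lemma.
\end{proof}

We write $\norm Y_*$ for the supremum of $\norm Y$ over the data with $\norm{E_e}\leq1$ for all $e$.

\begin{lemma}\label{l:poly}
If $Y$ is regular, there are polynomials $P_k$ in $U_e^{\pm1}$ and $E_e$, of degree at most $10(Ck)^{2\beta}+1$, such that $\norm{Q_k-P_k}_*\leq2^{-k}$.
\end{lemma}

\begin{proof}
Let $q$ be the size of $Q_k$. We may assume $C,\beta\geq1$ and that $q$ is an integer with $k\leq q\leq(Ck)^\beta$. Replace each exponential with its Taylor polynomial of order $10q$. If $\norm{E_e}\leq1$, each letter changes by at most $\ee^{-10q}$. Hence $Q_k$ changes by at most $2q\,\ee^{-9q}\leq2^{-k}$.
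\end{proof}

\section{Quantum theory.}\label{s:q}

\subsection{The Heisenberg equations.}

We have $L_{e,c}U_e=\T_cU_e$ and $L_{e,c}U_e^*=-U_e^*\T_c$. Moreover $\sum_c\T_cA\T_c=\Tr A$ and $\sum_c\T_c\Tr(\T_cA)=A$. For a smooth scalar function $f$, identified with $f\cdot1$, these identities give
\begin{gather}
\Pi_eU_w=\sum_{w=ueu'}x_u\,U_{eu'}-\sum_{w=ue^{-1}u'}x_{ue^{-1}}\,U_{u'},\label{eq:split}\\
\Pi_e(fU_w)=f\,\Pi_eU_w+(\Pi_ef)U_w,\label{eq:leib}\\
L_{e,c}x_w=\tr(\T_cD_eU_w),\qquad \Pi_ex_w=\hbar D_eU_w,\label{eq:grad}\\
\norm{\Pi_ef}^2=N^{-3}\langle f,\Delta_ef\rangle .\label{eq:dir}
\end{gather}
In these formulas the operators are applied to the functions on their right.

\begin{proposition}\label{p:heis}
The Heisenberg fields are the solution of \eqref{eq:int} for the datum $(U_e,E_e)$ on $\C^N\otimes\Hs$.
\end{proposition}

\begin{proof}
The electric part of $H(t)$ commutes with $\sum_e\Delta_e$, and the magnetic part is bounded on every Sobolev space. By the Dyson series, $\mathcal U(t)$ and its inverse preserve smooth functions. On smooth functions we have the operator identity
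\[
[\Delta_e,U_e]=\sum_c\bigl(L_{e,c}\T_cU_e+\T_cU_eL_{e,c}\bigr)=2N\Pi_eU_e-NU_e=2NE_eU_e .
\]
Moreover $\Pi_e$ commutes with every $\Delta_{e'}$, and \eqref{eq:grad} gives $iN^2[x_\ell,E_e]=-iD_eU_\ell$. Conjugation by $\mathcal U(t)$ preserves matrix products, so the Heisenberg fields satisfy \eqref{eq:cl} on smooth functions. These form a core for $E_e$ and for $E_e(t)$. Duhamel's formula then gives \eqref{eq:int}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:1}.}

Set
\begin{equation}\label{eq:comm}
U'_e(t)=iN^2[W_{\ell'}(s),U_e(t)],\qquad E_e'(t)=iN^2[W_{\ell'}(s),E_e(t)] .
\end{equation}
The commutator is a derivation, so these operators solve \eqref{eq:lin} on smooth functions. In particular they are bounded, and $\partial_t(U_e^*U_e')=ia_eU_e^*E_e'U_e$. It follows that
\[
\norm{U_e'(t)}\leq K\Bigl|\int_s^t\norm{E_e'}\Bigr|,\qquad
\norm{E'_e(t)}\leq|\ell'|_e+C\sum_{\dist(e,e')\leq R}\Bigl|\int_s^t\norm{U'_{e'}}\Bigr| .
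\]
By Gronwall's lemma, for both signs of $t-s$,
\begin{equation}\label{eq:LR}
\sum_e\ee^{\dist(e,\ell')}\bigl(\norm{U_e'(t)}+\norm{E_e'(t)}\bigr)\leq|\ell'|\,\ee^{C|t-s|}.
\end{equation}
Since $iN^2[W_{\ell'}(s),W_\ell(t)]=\tr U'_\ell(t)$, this proves point i.

The eigenvalue of $\Delta_e$ in the representation with highest weight $\nu$ is $\sum_i\nu_i^2+\sum_{i<j}(\nu_i-\nu_j)$, which is at least $N$ unless $\nu=0$. Thus $N^{-1}\sum_e\Delta_e\geq1$ on the orthogonal complement of $\Omega$. Let $A=W_\ell(t)$. From $\Pi_e\Omega=0$ and \eqref{eq:dir} we get
\[
\norm{(A-\langle A\rangle)\Omega}^2\leq N^2\sum_e\norm{\Pi_eA\Omega}^2\leq N^2\sum_e\norm{[E_e,A]}^2 .
\]
By \eqref{eq:LR}, with $(\ell',s,t)$ replaced by $(\ell,t,0)$, the right hand side is at most $N^{-2}|\ell|^2\ee^{2Ct}$. This proves point ii. \qed

\subsection{The cut off in the number of quanta.}

Let $\Hs_q$ be the space of polynomials of degree at most $q$ in the entries of the $U_e$ and their conjugates. Define $\widetilde E_e=E_e\mathbf 1(|E_e|\leq1)$. A tilde on an operator means that it is evaluated on the datum $(U_e,\widetilde E_e)$.

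\begin{lemma}\label{l:cut}
The space $\C^N\otimes\Hs_q$ is invariant under $E_e$, and $\norm{E_e}\leq\frac12+\frac qN$ on it. Let $Z_1,\dots,Z_n$ be polynomials or exponential polynomials whose degrees or sizes sum to at most $N/2$. Then
\[
\langle\tr Z_1\cdots\tr Z_n\rangle=\langle\tr\widetilde Z_1\cdots\tr\widetilde Z_n\rangle .
\]
\end{lemma}

\begin{proof}
Under left translations of $U_e$, the space $\Hs_q$ is a quotient of a sum of tensor products of at most $q$ copies of the defining representation and its dual. On $\C^N$ tensored with such a product,
\[
\Pi_e=\sum_jp_j-\frac1N\sum_{j'}\phi_{j'} .
\]
Here $p_j$ projects $\C^N$ and the $j$th factor, one of those coming from $U_e$, onto their maximally entangled vector. The operator $\phi_{j'}$ exchanges $\C^N$ with a factor coming from $\overline{U_e}$. For $i\neq j$ we have $\norm{p_ip_j}=1/N$, so $\norm{\sum_jp_j}$ is at most one plus $1/N$ times the number of its terms. Hence $-q/N\leq\Pi_e\leq1+q/N$.

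Each letter $U_e^{\pm1}$ raises the degree by at most one, and functions of $E_e$ do not raise it. All the vectors that arise from $\Omega$ therefore lie in $\C^N\otimes\Hs_{\lfloor N/2\rfloor}$, where $E_e=\widetilde E_e$.
\end{proof}

\section{Classical limit of the Wilson loops.}\label{s:lim}

\subsection{Polynomials in the fields at time zero.}

We use the following known facts on independent Haar unitaries. Let $w_1,\dots,w_r\in\F$ have total length at most $q$.
\begin{enumerate}
\item[(H1)] For $N\geq q$, the product $\prod_{|j|\leq q}(N+j)^q\int\prod_i\Tr U_{w_i}$ is a polynomial in $N$. This follows from the Weingarten formula of \citet{CS}, since the Weingarten function of $S_k$ is a linear combination of the inverses of $\prod_{\square\in\nu}(N+c(\square))$, with $\nu\vdash k$ and $c$ the content.
\item[(H2)] The cumulant of $x_{w_1},\dots,x_{w_r}$ has an asymptotic expansion in integer powers of $\hbar$ and is $O(\hbar^{r-1})$ \citep{GN}. Moreover $\int x_w\to0$ for $w\neq1$ \citep{Vo}.
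\end{enumerate}

\begin{lemma}\label{l:alg}
Let $P_1,\dots,P_n$ be polynomials in $U_e^{\pm1}$ and $E_e$ whose degrees sum to at most $q\geq1$. Let $\mu_N(P)=\langle\tr P_1\cdots\tr P_n\rangle$ and $G(\hbar)=\prod_{j=1}^q(1-j^2\hbar)^q$.
\begin{enumerate}[i.]
\item For $N>q$ we have $\mu_N(P)=h(\hbar)/G(\hbar)$, with $h$ a polynomial of degree at most $3q^2$.
\item $h(0)=\prod_j\langle\omega,P_j^{\cl}\omega\rangle$.
\item $\kappa(\tr P_1,\dots,\tr P_n)=O(\hbar^{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathscr T$ be the algebra of polynomials in $\hbar$ and in commuting symbols $x_v$, indexed by the conjugacy classes of $\F$, with $x_1=1$. Formulas \eqref{eq:split}--\eqref{eq:grad} define $\Pi_e$ on $\mathscr T\otimes\C[\F]$ by
\begin{equation}\label{eq:formal}
\Pi_e(fw)=f\,\Pi_ew+\hbar\,(D_ef)\,w,\qquad D_ef=\sum_v\frac{\partial f}{\partial x_v}D_ev .
\end{equation}
This operation does not increase the total length of the words. On scalar functions, $\tr P$ acts by $f\mapsto\tr(P(f\cdot1))$.

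\emph{i.} The function $\tr P_1\cdots\tr P_n\Omega$ is a combination of products of at most $q$ nontrivial traces, of total length at most $q$. The coefficients are polynomials in $\hbar$ of degree at most $q$. By (H1), the integral of such a product, multiplied by $G$, is a Laurent polynomial in $N$ with exponents at least $-2q^2-2q$. It is bounded as $N\to\infty$, and by (H2) it contains only even powers. So it is a polynomial in $\hbar$ of degree at most $q^2+q$.

\emph{ii.} At $\hbar=0$, the operator \eqref{eq:formal} is $\mathscr T$-linear. By (H2), the integral becomes the substitution $x_v=0$ for $v\neq1$. After this substitution, \eqref{eq:split} says that $\Pi_ew=w$ if $w$ begins with $e$, and that $\Pi_ew=0$ otherwise. This is the datum \eqref{eq:master}, and $\tr$ becomes the coefficient of the empty word.

\emph{iii.} We work with formal power series in $z=(z_1,\dots,z_n)$. Let $S\in\mathscr T[[z]]$ have no constant term. By \eqref{eq:formal},
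\[
\ee^{-S/\hbar}\,\Pi_e\,\ee^{S/\hbar}=\Pi_e+D_eS .
\]
Hence $\tr P_j\,\ee^{S/\hbar}=\mathcal A_j(S)\ee^{S/\hbar}$ with $\mathcal A_j(S)\in\mathscr T[[z]]$. Solve $\partial_{z_j}S=\mathcal A_j(S)$ order by order, successively for $j=n,\dots,1$. This gives
\[
\ee^{z_1\tr P_1/\hbar}\cdots\ee^{z_n\tr P_n/\hbar}\,\Omega=\ee^{S/\hbar}
\]
for some $S\in\mathscr T[[z]]$ without constant term.

The $r$th cumulant of elements of $\mathscr T$ is $O(\hbar^{r-1})$. Indeed, by the formula for cumulants of products, it is a sum of products of cumulants of single traces, over partitions that connect the $r$ entries. Such partitions satisfy $\sum_B(|B|-1)\geq r-1$, and (H2) applies. Therefore every coefficient of
\[
\hbar\log\int\ee^{S/\hbar}=\sum_{r\geq1}\frac{\hbar^{1-r}}{r!}\,\kappa(S,\dots,S)
\]
is bounded as $N\to\infty$. The coefficient of $z_1\cdots z_n$ is $\hbar^{1-n}\kappa(\tr P_1,\dots,\tr P_n)$.
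\end{proof}

\begin{lemma}\label{l:markov}
In the setting of lemma~\ref{l:alg}, let $\mu^{(g)}(P)$ be the Taylor coefficients of $h/G$ at zero, and let $B=\prod_j\norm{P_j}_*$. Then $|\mu^{(g)}(P)|\leq C_gq^{12g}B$, and
\[
\Bigl|\mu_N(P)-\sum_{g<m}\mu^{(g)}(P)\hbar^g\Bigr|\leq C_mq^{12m}B\,\hbar^m\qquad\text{for }N\geq72q^4 .
\]
\end{lemma}

\begin{proof}
Let $N_0=72q^4$ and $\delta=N_0^{-2}$, and let $\norm\cdot_\infty$ be the supremum on $[0,\delta]$. By lemma~\ref{l:cut}, $|h(N^{-2})|\leq|\mu_N(P)|\leq B$ for all $N\geq N_0$. Every point of $[0,\delta]$ lies within $2\delta/N_0$ of one of these values $N^{-2}$. Markov's inequality for polynomials gives $\norm{h'}_\infty\leq18q^4\delta^{-1}\norm h_\infty$. Hence
\[
\norm h_\infty\leq B+\frac{36q^4}{N_0}\norm h_\infty ,
\]
that is, $\norm h_\infty\leq2B$. Iterating Markov's inequality, $\norm{h^{(g)}}_\infty\leq(Cq^{12})^gB$.

On the complex disc of radius $2\delta$ we have $|\log G|\leq1$. Thus $\norm{(1/G)^{(g)}}_\infty\leq C_g\delta^{-g}$ by Cauchy's estimate. Both claims now follow from the Leibniz rule and Taylor's formula.
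\end{proof}

\subsection{Proof of Theorem~\ref{t:2}.}

We prove the theorem for arbitrary regular $Y_1,\dots,Y_n$. By propositions~\ref{p:reg} and~\ref{p:heis}, this includes the observables.

Let $Q_{j,k}$ and $P_{j,k}$ be the approximations of $Y_j$ given by \eqref{eq:reg} and lemma~\ref{l:poly}. Enlarging $C$ and $\beta$, let $q_k=\lceil(Ck)^\beta\rceil$ bound the sum over $j$ of their sizes and of their degrees. We write $\mu_N(Y)=\langle\tr Y_1\cdots\tr Y_n\rangle$, and use the same notation for the other families. For $N\geq2q_k$, apply in turn \eqref{eq:reg}, lemma~\ref{l:cut}, lemma~\ref{l:poly} and lemma~\ref{l:cut} again:
\begin{equation}\label{eq:chain}
\begin{split}
\mu_N(Y)&=\mu_N(Q_k)+O(2^{-k})=\mu_N(\widetilde Q_k)+O(2^{-k})\\
&=\mu_N(\widetilde P_k)+O(2^{-k})=\mu_N(P_k)+O(2^{-k}).
\end{split}
\end{equation}

The difference $\mu_N(P_{k+1})-\mu_N(P_k)$ is a sum of $n$ terms, each containing one factor $P_{j,k+1}-P_{j,k}$. Lemma~\ref{l:markov} applies to each term with $B\leq C2^{-k}$ and $q=2q_{k+1}$. In particular the limit $\mu^{(g)}(Y)=\lim_k\mu^{(g)}(P_k)$ exists, and
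\begin{equation}\label{eq:tail}
|\mu^{(g)}(Y)-\mu^{(g)}(P_k)|\leq C\sum_{i\geq k}q_{i+1}^{12g}\,2^{-i}.
\end{equation}

We now tie the cut off to $N$. Let $k$ be the largest integer with $72(2q_k)^4\leq N$; the finitely many $N$ for which there is none are absorbed in the constants. Summing the estimates of lemma~\ref{l:markov} over the differences up to $k$ gives
\[
\Bigl|\mu_N(P_k)-\sum_{g<m}\mu^{(g)}(P_k)\hbar^g\Bigr|\leq C\hbar^m\sum_{i\geq0}q_{i+1}^{12m}\,2^{-i}\leq C\hbar^m .
\]
Since $k$ grows as a positive power of $N$, the errors in \eqref{eq:chain} and \eqref{eq:tail} are smaller than any power of $\hbar$. Therefore, for every $m$,
\[
\mu_N(Y)=\sum_{g<m}\mu^{(g)}(Y)\hbar^g+O(\hbar^m).
\]

The connected correlation is a polynomial in the moments of subfamilies, so it also has an expansion in powers of $\hbar$. Its coefficients are the limits of the corresponding coefficients for the $P_{j,k}$. By point iii of lemma~\ref{l:alg}, those of order less than $n-1$ vanish. This proves \eqref{eq:main}.

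The master datum has $\norm{E_e}=\frac12$, so $P_k^{\cl}\to Y^{\cl}$ in norm. Point ii of lemma~\ref{l:alg} then gives $c_0(Y)=\langle\omega,Y^{\cl}\omega\rangle$. \qed

\begin{proof}[Proof of the corollary]
Point i follows from \eqref{eq:main} with $n=1$, and with $n=2$ for the pair $Y^*,Y$. The $n$th connected correlation of the $\Phi(Y_j)$ is $O(N^{-1})$ for $n=1$ and $O(N^{2-n})$ for $n\geq3$. For $n=2$ it converges to $c_0$. This gives point ii. By \eqref{eq:comm}, point iii is point i for the regular function $U'_\ell(t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:3}.}\label{s:gs}

Set $\eta=17$ and $\xi=2\eta$. Let $\mathscr B$ be the Banach algebra of series $p=\sum_{w\in\F}p_ww$ with norm $\norm p_{\mathscr B}=\sum_w\xi^{|w|}|p_w|$.

In this section $v$ denotes a nontrivial conjugacy class, represented by a cyclically reduced word. A \emph{potential} is a translation invariant series $S=\sum_vS_vx_v$ with $S_{v^{-1}}=\overline{S_v}$ and
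\[
\norm S=|\Lambda|^{-1}\sum_v|v|\,\xi^{|v|}|S_v|<\infty .
\]
It defines a smooth real function. By translation invariance, $\norm{D_eS}_{\mathscr B}\leq d\norm S$, and clearly $\sum_e\norm{D_eS}_{\mathscr B}\leq|\Lambda|\norm S$.

A class function $\tau$ on $\F$ is \emph{admissible} if it is translation invariant, $|\tau|\leq1$ and $\tau(w^{-1})=\overline{\tau(w)}$. We put $\norm\tau_\eta=\sup_w\eta^{-|w|}|\tau(w)|$.

By \eqref{eq:grad} we have $N^{-1}\Delta_ex_v=\tr(\Pi_eD_eU_v)$. Hence \eqref{eq:split} gives
\begin{equation}\label{eq:lap}
\frac1N\sum_e\Delta_ex_v=|v|\,x_v+\sum_{(v',v'')}\pm\,x_{v'}x_{v''} .
\end{equation}
The sum runs over certain splittings of cyclic rotations of $v$ into two nonempty words. For each $0<k<|v|$, at most $|v|$ of them have $|v'|=k$ and $|v''|=|v|-k$. Indeed, for each of the $|v|$ rotations in $\sum_eD_ev$, at most one term of \eqref{eq:split} has a prefix of length $k$, because the word is reduced.

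\begin{lemma}\label{l:trial}
There is $\gamma_0(d)$ such that, for $\gamma\geq\gamma_0$ and every admissible $\tau$, there is a potential $S=S[\tau]$ with $\norm S\leq(288d)^{-1}$ for which
\begin{equation}\label{eq:local}
\begin{gathered}
\gamma^{-1}H_\gamma\,\ee^{N^2S}=(\mathrm{const}+\mathcal R)\,\ee^{N^2S},\\
\mathcal R=\frac{N^2}2\sum_vS_v\sum_{(v',v'')}\pm\,(x_{v'}-\tau(v'))(x_{v''}-\tau(v'')).
\end{gathered}
\end{equation}
The potential does not depend on $N$, and $\norm{S[\tau]-S[\tau']}\leq(72d)^{-1}\norm{\tau-\tau'}_\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:grad},
\[
\ee^{-N^2S}\gamma^{-1}H_\gamma\ee^{N^2S}=\frac{N^2}2\Bigl(\frac1N\sum_e\Delta_eS+\sum_e\tr(D_eS)^2-\frac2{\gamma^2}\sum_px_p\Bigr).
\]
In view of \eqref{eq:lap}, it is enough to solve, modulo constants,
\[
\sum_v|v|S_vx_v=-\sum_vS_v\sum_{(v',v'')}\pm\bigl(\tau(v')x_{v''}+\tau(v'')x_{v'}\bigr)-\sum_e\tr(D_eS)^2+\frac2{\gamma^2}\sum_px_p .
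\]
Divide the coefficient of each $x_v$ by $|v|$, and discard the constants. This gives a fixed point equation on potentials. Its three terms have norms at most $2\norm S/(\xi-1)$, $d\norm S^2$ and $C\gamma^{-2}$. For large $\gamma$, the map therefore sends the ball of radius $(288d)^{-1}$ into itself, with Lipschitz constant at most $\frac12$. Changing $\tau$ to $\tau'$ changes the map by at most $2\norm S\norm{\tau-\tau'}_\eta\sum_{k\geq1}2^{-k}$. This gives the last claim.
\end{proof}

From now on take $\tau_N(w)=\langle\Omega_\gamma,x_w\Omega_\gamma\rangle$, which is admissible, and $S=S[\tau_N]$. Let $\Psi$ be $\ee^{N^2S}$ normalized, and let $\sigma(w)=\langle\Psi,x_w\Psi\rangle$. For a smooth, real, normalized $\psi=f\Psi$ define
\[
\mathcal E_e(\psi)=\frac1N\sum_c\int|L_{e,c}f|^2\Psi^2,\qquad
\mathcal E(\psi)=\max_e\mathcal E_e(\psi),
\]
\[
X(\psi)=\sup_w\eta^{-|w|}\norm{(x_w-\sigma(w))\psi}.
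\]
Thus $\mathcal E$ is the excitation energy per link relative to $\Psi$, and $X\leq2$ measures the fluctuations of the loops.

\begin{lemma}\label{l:fluct}
We have $X(\psi)\leq3(\sqrt{\mathcal E(\psi)}+1)/N$ and $\mathcal E(\Omega_\gamma)\leq1$. Moreover $\tau_N$ converges to an admissible $\tau_\infty$, and $\norm{\tau_N-\tau_\infty}_\eta\leq C/N$.
\end{lemma}

\begin{proof}
Define
\[
\mathcal G_v(x)=\frac1{N\Psi^2}\sum_{e,c}L_{e,c}(\Psi^2L_{e,c}x_v)=|v|\,x_v+r_v(x).
\]
By \eqref{eq:lap} and \eqref{eq:grad},
\[
r_v(x)=\sum_{(v',v'')}\pm\,x_{v'}x_{v''}+2\sum_e\tr(D_eS\,D_eU_v),
\]
and we regard this as a function of the variables $x=(x_w)$. For variables bounded by one, $|r_v(x)-r_v(x')|\leq\sum_wc_w|x_w-x'_w|$, where
\begin{equation}\label{eq:lip}
\sum_wc_w\eta^{|w|}\leq\Bigl(\frac2{\eta-1}+2d\norm S\Bigr)|v|\,\eta^{|v|}\leq\frac14|v|\,\eta^{|v|}.
\end{equation}
Since $\int\mathcal G_v(x)\Psi^2=0$, we have $\mathcal G_v(\sigma)=-\int(r_v(x)-r_v(\sigma))\Psi^2$. Hence
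\begin{equation}\label{eq:SD}
|\mathcal G_v(\sigma)|\leq\tfrac14|v|\,\eta^{|v|}X(\Psi).
\end{equation}

\emph{Fluctuations.} Let $u=x_v-\sigma(v)$ and $y=\norm{u\psi}$. By \eqref{eq:grad}, $\sum_c|L_{e,c}x_v|^2\leq|v|_e^2/N$. Integrating by parts,
\[
\Bigl|\int f^2\bar u\,\mathcal G_v(x)\Psi^2\Bigr|\leq\frac{2y|v|\sqrt{\mathcal E(\psi)}}N+\frac{|v|^2}{N^2}.
\]
Now $|v|u=\mathcal G_v(x)-\mathcal G_v(\sigma)-(r_v(x)-r_v(\sigma))$. With \eqref{eq:lip} and \eqref{eq:SD} we obtain
\[
y^2\leq y\Bigl(\frac{\eta^{|v|}}4\bigl(X(\psi)+X(\Psi)\bigr)+\frac{2\sqrt{\mathcal E(\psi)}}N\Bigr)+\frac{|v|}{N^2}.
\]
It follows that
\[
X(\psi)\leq\frac14\bigl(X(\psi)+X(\Psi)\bigr)+\frac{2\sqrt{\mathcal E(\psi)}+1}N .
\]
Taking $\psi=\Psi$ gives $X(\Psi)\leq2/N$, and the first claim follows.

\emph{Energy.} Write $\mathcal E=\mathcal E(\Omega_\gamma)$. We have $\norm{\tau_N-\sigma}_\eta\leq X(\Omega_\gamma)$. So, for both $\psi=\Psi$ and $\psi=\Omega_\gamma$,
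\[
\norm{(x_w-\tau_N(w))\psi}\leq6\eta^{|w|}(\sqrt{\mathcal E}+1)/N .
\]
Since $|v|\eta^{|v|}\leq\xi^{|v|}$, this gives $|\langle\psi,\mathcal R\psi\rangle|\leq18|\Lambda|\norm S(\sqrt{\mathcal E}+1)^2$ for both states. On the other hand, by \eqref{eq:local},
\[
\gamma^{-1}\langle\psi,H_\gamma\psi\rangle=\mathrm{const}+\frac12\sum_e\mathcal E_e(\psi)+\langle\psi,\mathcal R\psi\rangle .
\]
The energy of $\Omega_\gamma$ is at most that of $\Psi$, and translation invariance gives $\sum_e\mathcal E_e(\Omega_\gamma)\geq|\Lambda|\mathcal E/d$. Hence
\[
\mathcal E\leq72d\norm S(\sqrt{\mathcal E}+1)^2\leq\tfrac14(\sqrt{\mathcal E}+1)^2 ,
\]
that is, $\mathcal E\leq1$.

\emph{Convergence.} We now know that $\norm{\tau_N-\sigma}_\eta\leq6/N$. By \eqref{eq:lip} and \eqref{eq:SD}, $|\mathcal G_v(\tau_N)|\leq C|v|\eta^{|v|}/N$. Subtract the corresponding relation for $N'\geq N$, in which $\mathcal G_v$ is built with $S[\tau_{N'}]$. This yields
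\[
\norm{\tau_N-\tau_{N'}}_\eta\leq\tfrac14\norm{\tau_N-\tau_{N'}}_\eta+2d\norm{S[\tau_N]-S[\tau_{N'}]}+C/N .
\]
By lemma~\ref{l:trial}, the second term is at most $\frac1{36}\norm{\tau_N-\tau_{N'}}_\eta$. So $(\tau_N)$ is a Cauchy sequence, with the stated rate.
\end{proof}

\begin{proof}[End of the proof of theorem~\ref{t:3}]
Define a bounded operator on $\mathscr B$ by
\[
\Pi_e^\infty w=\sum_{w=ueu'}\tau_\infty(u)\,eu'-\sum_{w=ue^{-1}u'}\tau_\infty(ue^{-1})\,u'+(D_eS[\tau_\infty])\,w .
\]
Its norm is at most $3$. For $p\in\mathscr B$ let $I(p)=p(U)\Omega_\gamma$, a smooth matrix valued function. By lemma~\ref{l:fluct},
\begin{equation}\label{eq:conc}
\norm{(x_w-\tau_\infty(w))\Omega_\gamma}\leq C\eta^{|w|}/N .
\end{equation}
Write $\Omega_\gamma=f\Psi$. Then $\Pi_e\Omega_\gamma=(D_eS)\Omega_\gamma+(\Pi_ef)\Psi$, and the last term has norm $\sqrt{\mathcal E_e(\Omega_\gamma)}/N\leq1/N$. Together with \eqref{eq:split}, \eqref{eq:leib}, \eqref{eq:conc} and lemma~\ref{l:trial}, this gives
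\[
\norm{\Pi_eI(p)-I(\Pi_e^\infty p)}\leq C\norm p_{\mathscr B}/N .
\]
By Duhamel's formula,
\begin{equation}\label{eq:inter}
\norm{\ee^{is\Pi_e}I(p)-I(\ee^{is\Pi_e^\infty}p)}\leq C\ee^{3|s|}\norm p_{\mathscr B}/N .
\end{equation}
We also have, exactly, $U_e^{\pm1}I(p)=I(e^{\pm1}p)$.

Let $\mathfrak h_\gamma$ be the Hilbert space obtained from $\mathscr B$ with the form $\tau_\infty(p^*p)=\lim_N\norm{I(p)}^2$, and let $\omega_\gamma$ be the class of $1$. Left multiplication by $e$ is unitary on $\mathfrak h_\gamma$. By \eqref{eq:inter}, $\ee^{is\Pi_e^\infty}$ extends to a strongly continuous unitary group, whose generator we call $E_e+\frac12$. These operators form the datum of the theorem.

Let $Z$ be a word with at most $q$ letters $U_e^{\pm1}$ and $\ee^{isE_e}$, $|s|\leq q$. Let $z\in\mathscr B$ be the result of applying the corresponding limiting operators to $1$. Then $\norm z_{\mathscr B}\leq C_q$ and $\tau_\infty(z)=\langle\omega_\gamma,Z^\gamma\omega_\gamma\rangle$. Iterating \eqref{eq:inter} gives $\norm{ZI(1)-I(z)}\leq C_q/N$. Taking the trace and using \eqref{eq:conc},
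\[
\bigl\lVert\bigl(\tr Z-\langle\omega_\gamma,Z^\gamma\omega_\gamma\rangle\bigr)\Omega_\gamma\bigr\rVert\leq C_q/N .
\]
The same bound holds for exponential polynomials of size $q$, with a larger $C_q$.

Finally, let $Y$ be an observable. By propositions~\ref{p:reg} and~\ref{p:heis}, estimate \eqref{eq:reg} holds both for the quantum datum and for the limiting one. Hence, for every $k$,
\[
\bigl\lVert\bigl(\tr Y-\langle\omega_\gamma,Y^\gamma\omega_\gamma\rangle\bigr)\Omega_\gamma\bigr\rVert\leq2C2^{-k}+C'_k/N ,
\]
with constants independent of $M$. Let $N\to\infty$, and then $k\to\infty$.
\end{proof}

\end{document}
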